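\documentclass[12pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf1}
\newcommand{\ii}{\mathrm i}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Span}{\operatorname{span}_{\C}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ch}{\operatorname{ch}}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\arabic*),itemsep=2pt}
\begin{document}
\begin{center}
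{\Large\bfseries $C_2$-cofiniteness and rationality of vertex operator algebras\\[3pt]
generated by strongly rational subalgebras\par}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that any family of $C_2$-cofinite unitary subalgebras of a unitary vertex operator algebra generates a $C_2$-cofinite vertex operator algebra.
If the subalgebras are strongly rational and their nontrivial irreducible modules have positive conformal weights, then the algebra they generate has the same properties.
Nothing is assumed about the relative position of the subalgebras, and strong generation is not assumed.
In particular, a unitary vertex operator algebra generated by Hermitian Ising vectors, or more generally by semisimple currents and Hermitian Virasoro vectors of central charge less than one, is rational, $C_2$-cofinite, and regular.
\end{abstract}
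{\small\tableofcontents}

\section{Introduction}\label{sec:intro}

\subsection{Background}
The representation theory of a vertex operator algebra $V$ is governed by two conditions that go back to \cite{Z}.
One is rationality, which asks that admissible modules be completely reducible.
The other is $C_2$-cofiniteness, which asks that
\[
 C_2(V)=\Span\{a_{-2}b:a,b\in V\}
\]
have finite codimension.
In CFT type, the two together are equivalent to regularity \cite{DLM1,Li,ABD}, and Zhu conjectured that the first implies the second.
A simple, self-contragredient, rational, $C_2$-cofinite vertex operator algebra of CFT type is called \emph{strongly rational}.
Its modules form a modular tensor category \cite{H1}.

Both conditions are hard to verify directly, so one wants to know which constructions preserve them.
This is known for tensor products and for finite orbifolds \cite{DMZ,CM,Ri}, and in part for cosets \cite{Mc}.
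Many vertex operator algebras, however, are specified by generators.
Sun and Yang \cite{SY} recently proved Zhu's conjecture when $V$ is generated by $V_1$ and when $V$ is strongly generated by $V_2$.
They show that a rational $V$ is then a tensor product of affine vertex operator algebras at positive integral levels, or of Virasoro minimal models.
As they point out, their method does not reach algebras that are generated but not strongly generated by $V_2$, such as the moonshine module.
Nor does it reach algebras that need generators of both weights, or of higher weight.

\subsection{The problem and the main results}
In the classification of \cite{SY}, the rational building blocks commute with one another.
We ask what happens when they do not.
\begin{quote}
\emph{Is a vertex operator algebra generated by strongly rational subalgebras again strongly rational?}
\end{quote}
This is a question of Burnside type.
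Products of fields from different subalgebras give new fields of arbitrarily large weight, and it is not clear in advance that there is a finite strong generating set.
We answer the question for unitary vertex operator algebras.

We call a strongly rational vertex operator algebra \emph{positive} if every irreducible module other than the adjoint module has positive lowest conformal weight.
Unitary minimal models, affine vertex operator algebras at positive integral levels, and lattice vertex operator algebras are positive.

\begin{theorem}\label{thm:main}
Let $V$ be a unitary vertex operator algebra of CFT type with conformal vector $\omega$.
Let $(U^i)_{i\in I}$ be any family of unitary subalgebras, and let $W$ be the vertex subalgebra that they generate.
\begin{enumerate}
\item If every $U^i$ is $C_2$-cofinite, then $W$ is $C_2$-cofinite.
\item If every $U^i$ is strongly rational and positive, then so is $W$. In particular, $W$ is regular.
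\end{enumerate}
If $\omega\in W$, both conclusions also hold with $V$ in place of $W$.
\end{theorem}

According to the preprint \cite{OAI}, all irreducible modules of a unitary strongly rational vertex operator algebra are unitarizable.
This makes the positivity hypothesis in (2) automatic.
We keep the hypothesis so that our proofs do not depend on that result.

The passage from (1) to (2) does not use unitarity.
It is our second theorem; semi-conformal subalgebras are defined in Section~\ref{subsec:modes}.

\begin{theorem}\label{thm:rational}
Let $V$ be a simple, self-contragredient, $C_2$-cofinite vertex operator algebra of CFT type.
Suppose that $\omega$ lies in the vertex subalgebra generated by a family of positive strongly rational semi-conformal subalgebras.
Then $V$ is strongly rational and positive.
\end{theorem}

For generators of conformal weights one and two we obtain the following.
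An \emph{Ising vector} is a Virasoro vector generating the minimal model of central charge $\frac12$.

\begin{corollary}\label{cor:low}
Let $V$ be a unitary vertex operator algebra of CFT type.
Let $\mathfrak s\subseteq V_1$ be a semisimple Lie subalgebra stable under the PCT operator, possibly zero.
Let $\mathcal E\subseteq V_2$ be any set of Hermitian Virasoro vectors of central charge less than $1$.
Then $\mathfrak s\cup\mathcal E$ generates a positive strongly rational vertex operator algebra.
In particular, every set of Hermitian Ising vectors generates a regular vertex operator algebra, whose central charge is a rational number.
\end{corollary}

The corollary applies to the usual setting for Ising vectors, a real vertex operator algebra with a positive-definite invariant form and $V_1=0$ \cite{M1,Sa}.
It applies, for example, to every set of Ising vectors in the real moonshine module.
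Theorem~\ref{thm:main} also shows that every unitary vertex operator algebra has a canonical rational part.

\begin{corollary}\label{cor:largest}
A unitary vertex operator algebra of CFT type has a largest $C_2$-cofinite unitary subalgebra.
It also has a largest positive strongly rational unitary subalgebra $V^{\mathrm{rat}}$, and the commutant of $V^{\mathrm{rat}}$ contains no such subalgebra other than $\C\one$.
\end{corollary}

Zhu's conjecture thus holds for the algebras in Theorem~\ref{thm:main}, and in (2) rationality is a conclusion rather than a hypothesis.
We do not prove the conjecture in general.
We also do not know whether Theorem~\ref{thm:main}~(1) holds without unitarity; see Remark~\ref{rem:hypotheses}.

\subsection{Related work}
When $\omega$ is a sum of conformal vectors of mutually commuting rational subalgebras, $V$ is an extension of their tensor product.
Framed vertex operator algebras are the main example \cite{DMZ,DGH}.
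For subalgebras that do not commute, the results known to us concern particular configurations.

Miyamoto \cite{M1} began the study of algebras generated by Ising vectors.
Sakuma \cite{Sa} determined the Griess algebras generated by two of them in the positive-definite case.
The corresponding vertex operator algebras were constructed in \cite{LYY} and have been studied one at a time; see \cite{SaY,DJY}.
The closest earlier result is that of Jiang, Lam, and Yamauchi \cite{JLY}.
They classify the simple algebras of OZ type generated by Ising vectors of $\sigma$-type, and deduce rationality and $C_2$-cofiniteness from the classification.
They do not assume unitarity, and they obtain a list, which we do not.
On the other hand, Corollary~\ref{cor:low} has no $\sigma$-type condition and needs no classification.
Parafermion vertex operator algebras are generated by their rank one subalgebras; their $C_2$-cofiniteness and rationality are proved in \cite{ALY,DR} by arguments specific to them.

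Criteria for a $C_2$-cofinite vertex operator algebra to be rational are given in \cite{Mc,WY}.
They require semisimplicity of the Zhu algebra, or the absence of pseudo-traces from the $S$-transform of the vacuum trace function.
Theorem~\ref{thm:rational} uses instead the rigidity theorem of Etingof and Penneys \cite{EP}.

Several ingredients are borrowed.
The bounded pole order of functionals on $V/C_2(V)$ underlies \cite{Li}.
Smeared fields without energy bounds appear in \cite{RTT}.
The repeated use of the Cauchy--Schwarz inequality is familiar from chessboard estimates \cite{FILS}.
The comparison of growth with lowest weights follows the idea of the effective central charge \cite{DM}, and the modular covariance of branching functions is classical \cite{KW}.

\subsection{Outline of the proof and organization of the paper}
For Theorem~\ref{thm:main}~(1), let $f$ be a homogeneous unit vector orthogonal to $C_2(V)$.
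We must bound its weight $(f|L(0)f)$.
With respect to each single $U^i$, the vector $f$ has bounded energy, so the moments of a field of $U^i$ in the state $f$ are bounded independently of $f$.
Fields from different subalgebras commute when smeared over disjoint arcs of the circle, so their joint moments are bounded as well.
The correlation functions in the state $f$ are rational functions of bounded degree, and are therefore controlled by their values on disjoint arcs.
Since $\omega$ is built from the given fields, $(f|L(0)f)$ is bounded.

For Theorem~\ref{thm:rational}, take an irreducible module of minimal lowest weight.
The growth of branching functions shows that its top level is a vacuum for each $U^i$, and hence for $V$.
It follows that the adjoint module is projective.
The theorem of \cite{EP} then makes every irreducible module rigid, and therefore projective.

Section~\ref{sec:prelim} fixes notation and states the results that we quote.
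Sections~\ref{sec:c2} and~\ref{sec:rat} contain the two arguments above.
Section~\ref{sec:low} proves the corollaries and discusses the hypotheses.

\section{Preliminaries}\label{sec:prelim}
Section~\ref{subsec:modes} records two elementary facts about modes, and Section~\ref{subsec:unitary} reviews unitary subalgebras.
Sections~\ref{subsec:modular} and~\ref{subsec:tensor} state the theorems on modular invariance and tensor categories needed in Section~\ref{sec:rat}.
Unless stated otherwise, vertex operator algebras are over $\C$ and of CFT type, that is, $V=\bigoplus_{n\ge0}V_n$ with $V_0=\C\one$.

\subsection{Modes, correlation functions, and subalgebras}\label{subsec:modes}
Write $Y(a,z)=\sum_na_nz^{-n-1}$. For $a\in V_d$, set
\[
 a(n)=a_{n+d-1},\qquad \widehat a(z)=\sum_{n\in\Z}a(n)z^{-n}=z^dY(a,z),\qquad o(a)=a(0).
\]
Then $a(n)$ lowers weights by $n$, and for homogeneous $b$,
\begin{equation}\label{eq:comm}
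 [a(m),b(n)]=\sum_{j\ge0}\binom{m+d-1}{j}(a_jb)(m+n).
\end{equation}

\begin{lemma}\label{lem:correlation}
Let $a^i\in V_{d_i}$ for $1\le i\le k$, and let $D=\prod_{i<j}(z_i-z_j)^N$ with $N=2\max d_i$.
For $f\in V_n$ and $f'\in V_n^*$, put
\[
 F=\langle f',\widehat a^1(z_1)\cdots\widehat a^k(z_k)f\rangle,\qquad P=DF.
\]
\begin{enumerate}
\item $P$ does not depend on the order of the fields. It is a homogeneous Laurent polynomial of the same degree as $D$, and $F$ is the expansion $\iota(P/D)$ of $P/D$ in $|z_1|>\cdots>|z_k|$.
\item For every Laurent polynomial $Q$, the coefficients of $\iota(Q/D)$ grow at most polynomially in the exponents.
\item Let $v=a^1_{m_1}\cdots a^k_{m_k}\one$. There is a linear functional $\Lambda$ on Laurent polynomials, depending only on the $d_i$ and $m_i$, such that $\langle f',o(v)f\rangle=\Lambda(P)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assertion (1) is locality and rationality of products \cite[Section~3.5]{FHL}.
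For (2), put $t_i=z_{i+1}/z_i$.
Up to a monomial, $\iota(1/D)=\prod_{i<j}(1-t_i\cdots t_{j-1})^{-N}$.
The coefficients of total degree $m$ in this series are bounded by the coefficient of $t^m$ in $(1-t)^{-Nk^2-1}$.
For (3), associativity \cite[Section~3.5]{FHL} shows that
$\langle f',Y(Y(a^1,x_1)\cdots Y(a^k,x_k)\one,z)f\rangle$
is the expansion of $z_1^{-d_1}\cdots z_k^{-d_k}P/D$ at $z_i=z+x_i$ in $|z|\gg|x_1|\gg\cdots\gg|x_k|$.
The number $\langle f',o(v)f\rangle$ is one coefficient of this expansion.
\end{proof}

\begin{lemma}\label{lem:vacuumlike}
Let $w$ be a vector in a weak $V$-module $M$.
Then $A(w)=\{v\in V:v_nw=0\text{ for all }n\ge0\}$ is a vertex subalgebra.
If $\omega\in A(w)$, then $v\mapsto v_{-1}w$ is a module homomorphism $V\to M$ sending $\one$ to $w$.
\end{lemma}
\begin{proof}
For $a,b\in A(w)$ and $n\ge0$, every term of
\[
 (a_mb)_n=\sum_{i\ge0}(-1)^i\binom mi\bigl(a_{m-i}b_{n+i}-(-1)^mb_{m+n-i}a_i\bigr)
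\]
annihilates $w$.
If $\omega\in A(w)$, then $L(-1)w=0$, and the second assertion follows from \cite[Section~4.7]{LL}.
\end{proof}

\begin{definition}
A \emph{semi-conformal subalgebra} of $V$ is a vertex subalgebra $U$ with its own conformal vector $\omega^U\in V_2$ such that $(\omega-\omega^U)_nU=0$ for $n\ge0$.
We write $L^U(n)=\omega^U_{n+1}$ and $L'(n)=L(n)-L^U(n)$.
\end{definition}

Thus $L(n)=L^U(n)$ on $U$ for $n\ge-1$.
On every weak $V$-module, $L'(0)$ commutes with the modes of $U$.

\subsection{Unitary vertex operator algebras}\label{subsec:unitary}
We follow \cite{DL} and \cite[Section~5]{CKLW}.
A \emph{unitary} vertex operator algebra carries a scalar product $(\cdot|\cdot)$, linear in the second variable, and an antilinear involutive automorphism $\theta$, the \emph{PCT operator}.
They satisfy
\[
 (u|Y(a,z)v)=\bigl(Y(e^{zL(1)}(-z^{-2})^{L(0)}\theta a,z^{-1})u\,\big|\,v\bigr),
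\]
where $z$ is treated as a real formal variable.
Such an algebra is simple and self-contragredient.
A vector $a\in V_d$ is called \emph{Hermitian} if $L(1)a=0$ and $\theta a=(-1)^da$.
In that case
\begin{equation}\label{eq:adjoint}
 (u|a(n)v)=(a(-n)u|v),\qquad u,v\in V,\ n\in\Z.
\end{equation}
A \emph{unitary subalgebra} is a vertex subalgebra stable under $\theta$ and $L(1)$.
We use the following facts from \cite[Section~5]{CKLW}.

\begin{proposition}\label{prop:unitary}
Let $U$ be a unitary subalgebra of a unitary vertex operator algebra $V$.
\begin{enumerate}
\item $U$ is a unitary vertex operator algebra and a semi-conformal subalgebra, with $\omega^U$ the orthogonal projection of $\omega$ to $U$. The operators $L^U(0)$ and $L'(0)$ are symmetric and nonnegative on $V$.
\item $U$ is spanned by the vectors $L(-1)^ma$ with $m\ge0$ and $a\in U$ Hermitian.
\item The commutant of $U$ is a unitary subalgebra. So is every vertex subalgebra generated by Hermitian vectors, and in particular every one generated by unitary subalgebras.
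\end{enumerate}
\end{proposition}

\subsection{\texorpdfstring{$C_2$}{C2}-cofiniteness and modular invariance}\label{subsec:modular}
Let $\Mod(V)$ be the category of grading-restricted generalized $V$-modules.
Its objects are direct sums of finite-dimensional generalized $L(0)$-eigenspaces $M_{[\lambda]}$, with weights bounded below.
Put $C_2(M)=\Span\{a_{-2}w:a\in V,\ w\in M\}$.

\begin{proposition}[\cite{Bu,ABD,M2,H2}]\label{prop:c2facts}
Let $V$ be $C_2$-cofinite.
\begin{enumerate}
\item There are finitely many irreducible modules $M$ up to isomorphism, and $\dim M/C_2(M)<\infty$ for each of them.
\item Every finitely generated weak module belongs to $\Mod(V)$. Every object of $\Mod(V)$ has finite length, and $\Mod(V)$ has a projective generator.
\item The central charge and the weights of all objects of $\Mod(V)$ are rational numbers.
\end{enumerate}
\end{proposition}

Let $V$ be $C_2$-cofinite of central charge $c$, and put $q=e^{2\pi\ii\tau}$.
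For an irreducible module $X$, let $F_X(v,\tau)=\Tr_Xo(v)q^{L(0)-c/24}$.
For $M\in\Mod(V)$, let $\ch_M(\tau)=\sum_\lambda\dim M_{[\lambda]}\,q^{\lambda-c/24}$.
These series converge on the upper half-plane.
We write $V=\bigoplus_kV_{[k]}$ for the square-bracket grading of \cite{Z}.

Fix a projective generator $G$ of $\Mod(V)$, and let $E=\End_V(G)$.
Each $G_{[\lambda]}$ is a projective $E$-module, and the nilpotent part $\nu$ of $L(0)$ on $G$ is a central element of $E$.
Let $\varphi$ be a linear functional on $E$ with $\varphi(xy)=\varphi(yx)$.
For a finite-dimensional projective $E$-module $Q$, let $\varphi_Q:\End_E(Q)\to\C$ be the composite of the Hattori--Stallings trace with $\varphi$.
It is additive on direct sums, and $\varphi_{\C^d\otimes Q}(A\otimes B)=\Tr(A)\varphi_Q(B)$.
The associated \emph{pseudo-trace function} is
\[
 \Phi_\varphi(v,\tau)=\sum_\lambda\varphi_{G_{[\lambda]}}\bigl(o(v)e^{2\pi\ii\tau\nu}\bigr)q^{\lambda-c/24}.
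\]
Every such $Q$ is a sum of at most $\dim Q$ indecomposable projective modules, taken from a finite list.
Hence there are constants $C$ and $m$, independent of $Q$, such that
\begin{equation}\label{eq:pseudobound}
 \bigl|\varphi_Q(e^{2\pi\ii\tau\nu})\bigr|\le C(1+|\tau|)^m\dim Q.
\end{equation}

Part (1) of the next proposition is Miyamoto's modular invariance theorem \cite{M2}, in the form with a projective generator established in \cite{GZ}.
Part (2) is Zhu's theorem \cite{Z}, together with the nonvanishing of quantum dimensions \cite{H1,DJX}.

\begin{proposition}\label{prop:modular}
\begin{enumerate}
\item Let $V$ be $C_2$-cofinite. For each irreducible module $X$ there is a functional $\varphi$ as above such that
\[
 F_X(v,-1/\tau)=\tau^k\Phi_\varphi(v,\tau),\qquad v\in V_{[k]}.
\]
\item Let $U$ be strongly rational, with irreducible modules $M^0=U,M^1,\ldots,M^r$ and trace functions $F_0,\ldots,F_r$.
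There is an invertible matrix $(S_{jl})$, with $S_{j0}\ne0$ for all $j$, such that
\[
 F_j(u,-1/\tau)=\tau^k\sum_lS_{jl}F_l(u,\tau),\qquad u\in U_{[k]}.
\]
\end{enumerate}
\end{proposition}

\subsection{Tensor products and rigidity}\label{subsec:tensor}
\begin{proposition}[\cite{H2,HLZ}]\label{prop:tensor}
If $V$ is $C_2$-cofinite, then $\Mod(V)$ is a braided monoidal category with unit $V$, and its tensor product $\boxtimes$ is right exact in each variable.
For each nonzero module $X$ there is a nonzero morphism $X'\boxtimes X\to V'$, where the prime denotes the contragredient module.
\end{proposition}

\begin{proposition}[\cite{EP}]\label{prop:EP}
Let $\mathcal C$ be a $\C$-linear braided monoidal category that is additive and idempotent complete, has finite-dimensional morphism spaces, and satisfies $\End(\one)=\C$.
Let $X$ be an indecomposable object such that $\one$ is a direct summand of $Y\otimes X$ for some $Y$.
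If $\dim\End(X^{\otimes n})<n!$ for some $n$, then $X$ is rigid.
\end{proposition}

\section{Correlation functions and \texorpdfstring{$C_2$}{C2}-cofiniteness}\label{sec:c2}
In this section $V$ is unitary, and we prove Theorem~\ref{thm:main}~(1).
Section~\ref{subsec:K} studies the orthogonal complement of $C_2(V)$ with respect to one subalgebra.
Section~\ref{subsec:smeared} combines the resulting bounds for several subalgebras.
Section~\ref{subsec:proofc2} completes the proof.

\subsection{The orthogonal complement of \texorpdfstring{$C_2(V)$}{C2(V)}}\label{subsec:K}
Let $K$ be the orthogonal complement of $C_2(V)$ in $V$, and let $\Sigma$ be the set of homogeneous unit vectors in $K$.
Since $C_2(V)$ is graded and each $V_n$ is finite-dimensional, $V=K\oplus C_2(V)$.
Thus $V$ is $C_2$-cofinite if and only if the weights of the vectors in $\Sigma$ are bounded.

\begin{lemma}\label{lem:pole}
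If $a\in V_d$ is Hermitian and $f\in K$, then $a(n)f=0$ for $n>d$.
\end{lemma}
\begin{proof}
For $n>d$, the operator $a(-n)=a_{d-1-n}$ maps $V$ into $C_2(V)$. Now apply \eqref{eq:adjoint}.
\end{proof}

\begin{lemma}\label{lem:decomposition}
Let $U$ be a $C_2$-cofinite unitary subalgebra.
Then $V$ is an orthogonal direct sum $\bigoplus_\alpha M_\alpha$ of graded irreducible $U$-submodules, which fall into finitely many classes under isometric isomorphism.
The orthogonal complement $K_\alpha$ of $\Span\{u_{-2}w:u\in U,\ w\in M_\alpha\}$ in $M_\alpha$ is finite-dimensional, and $K\subseteq\bigoplus_\alpha K_\alpha$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:unitary}~(1), $V$ is the orthogonal sum of the eigenspaces of $L'(0)$.
Each of them is an ordinary $U$-module.
The adjoint of a mode of $U$ is a linear combination of modes of $U$, so the orthogonal complement of a submodule is a submodule.
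Each eigenspace is therefore an orthogonal sum of irreducible submodules, and these are stable under $L(0)$.

By Schur's lemma, an isomorphism between two summands is a multiple of an isometry.
Both finiteness assertions now follow from Proposition~\ref{prop:c2facts}~(1).
Finally, $u_{-2}w\in C_2(V)$ for $u\in U$ and $w\in M_\alpha$, so the $M_\alpha$-component of a vector of $K$ lies in $K_\alpha$.
\end{proof}

\subsection{Smeared fields and moment estimates}\label{subsec:smeared}
Let $\mathcal H$ be the Hilbert space completion of $V$.
A \emph{test pair} $B=(a,\phi)$ consists of a Hermitian vector $a$ and a real smooth function $\phi=\sum_n\widehat\phi(n)z^n$ on the unit circle.
For test pairs $B_i=(a^i,\phi_i)$ and $f\in V$, set
\begin{equation}\label{eq:smeared}
 B_1\cdots B_kf=\sum_{n_1,\ldots,n_k\in\Z}\widehat\phi_1(n_1)\cdots\widehat\phi_k(n_k)\,a^1(n_1)\cdots a^k(n_k)f.
\end{equation}
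We use only these vectors, so no question of domains or self-adjointness arises.

\begin{lemma}\label{lem:smeared}
The series \eqref{eq:smeared} converges absolutely in $\mathcal H$. Moreover:
\begin{enumerate}
\item $(B_1B_2\cdots B_kf\,|\,B'_1\cdots B'_lf)=(B_2\cdots B_kf\,|\,B_1B'_1\cdots B'_lf)$;
\item if $\phi_i$ and $\phi_{i+1}$ have disjoint supports, then interchanging $B_i$ and $B_{i+1}$ does not change \eqref{eq:smeared}.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $f$ is homogeneous.
By \eqref{eq:adjoint}, $\|a^1(n_1)\cdots a^k(n_k)f\|^2$ is a coefficient of a correlation function of $2k$ fields.
By Lemma~\ref{lem:correlation}~(1), (2), it grows at most polynomially in the $n_i$.
The Fourier coefficients of the $\phi_i$ decay rapidly, so the series converges absolutely.
Assertion (1) follows termwise from \eqref{eq:adjoint}, since $\overline{\widehat\phi_1(n)}=\widehat\phi_1(-n)$.

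For (2), the difference of the two series is absolutely convergent.
We sum it first over $n_i$, keeping $l=n_i+n_{i+1}$ and all other indices fixed.
By \eqref{eq:comm}, this partial sum is a finite linear combination of fixed vectors, with coefficients
\[
 \sum_{m\in\Z}p(m)\,\widehat\phi_i(m)\,\widehat\phi_{i+1}(l-m),\qquad p\text{ a polynomial}.
\]
Such a coefficient is the $l$-th Fourier coefficient of $\bigl(p(z\partial_z)\phi_i\bigr)\phi_{i+1}$, and this function is zero.
\end{proof}

Call a Hermitian vector \emph{cofinite} if it lies in some $C_2$-cofinite unitary subalgebra.

\begin{proposition}\label{prop:moments}
Let $B_i=(a^i,\phi_i)$, $1\le i\le k$, be test pairs in which the $a^i$ are cofinite and the $\phi_i$ have pairwise disjoint supports.
Then, for all $m_1,\ldots,m_k\ge0$,
\[
 \sup_{f\in\Sigma}\|B_1^{m_1}\cdots B_k^{m_k}f\|<\infty.
\]
\end{proposition}
\begin{proof}
Let $k=1$, and apply Lemma~\ref{lem:decomposition} to a $C_2$-cofinite unitary subalgebra containing $a^1$.
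The linear map $w\mapsto B_1^{m_1}w$ sends $K_\alpha$ into the closure of $M_\alpha$.
It is bounded because $K_\alpha$ is finite-dimensional, and its norm depends only on the isometry class of $M_\alpha$.
Let $C$ be the largest of these finitely many norms.
Write $f\in\Sigma$ as a finite sum $\sum_\alpha f_\alpha$ with $f_\alpha\in K_\alpha$. By orthogonality,
\[
 \|B_1^{m_1}f\|^2=\sum_\alpha\|B_1^{m_1}f_\alpha\|^2\le C^2\sum_\alpha\|f_\alpha\|^2=C^2.
\]

For $k>1$, Lemma~\ref{lem:smeared} and the Cauchy--Schwarz inequality give
\begin{align*}
 \|B_1^{m_1}\cdots B_k^{m_k}f\|^2
 &=\bigl(B_1^{2m_1}f\,\big|\,B_2^{2m_2}\cdots B_k^{2m_k}f\bigr)\\
 &\le\|B_1^{2m_1}f\|\,\|B_2^{2m_2}\cdots B_k^{2m_k}f\|.
\end{align*}
The assertion follows by induction on $k$.
\end{proof}

We now pass from disjoint arcs to coincident points.
This step relies on the bound in Lemma~\ref{lem:pole} being independent of $f$.

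\begin{proposition}\label{prop:zeromode}
Let $a^1,\ldots,a^k$ be cofinite Hermitian vectors, and let $v=a^1_{m_1}\cdots a^k_{m_k}\one$ with $m_i\in\Z$.
Then $\sup_{f\in\Sigma}|(f|o(v)f)|<\infty$.
\end{proposition}
\begin{proof}
Let $d_i=\wt a^i$, and take $D$ as in Lemma~\ref{lem:correlation}. For $f\in\Sigma$, put
\[
 P_f=D\cdot\bigl(f\,\big|\,\widehat a^1(z_1)\cdots\widehat a^k(z_k)f\bigr).
\]
By Lemma~\ref{lem:correlation}~(1), we may compute $P_f$ with $\widehat a^i(z_i)$ placed next to $f$ on the right.
Lemma~\ref{lem:pole} then shows that every exponent of $z_i$ in $P_f$ is at least $-d_i$.
Also, $P_f$ is homogeneous of degree $\deg D$.
The Laurent polynomials with these two properties form a finite-dimensional space $\mathcal P$, which does not depend on $f$.

Let $P\in\mathcal P$.
By Lemma~\ref{lem:correlation}~(2), $\iota(P/D)$ is the Fourier series of a distribution on the torus $(S^1)^k$, and the product of this distribution with $D$ is $P$.
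Let $\phi=(\phi_1,\ldots,\phi_k)$ be real smooth functions with pairwise disjoint supports.
Then $D$ does not vanish on the support of $\phi_1(z_1)\cdots\phi_k(z_k)$.
So the value of the distribution on this test function is
\[
 \lambda_\phi(P)=\int_{(S^1)^k}\phi_1(z_1)\cdots\phi_k(z_k)\,\frac PD\,d\mu,
\]
where $\mu$ is the normalized Haar measure.
If $\lambda_\phi(P)=0$ for all such $\phi$, then $P$ vanishes at every point of the torus with distinct coordinates, so $P=0$.
Hence finitely many of the $\lambda_\phi$ span the dual space of $\mathcal P$.

With $B_i=(a^i,\phi_i)$, we have $\lambda_\phi(P_f)=(f|B_1\cdots B_kf)$.
This is bounded on $\Sigma$ by Proposition~\ref{prop:moments}.
Therefore $\{P_f:f\in\Sigma\}$ is a bounded subset of $\mathcal P$.
By Lemma~\ref{lem:correlation}~(3), $(f|o(v)f)=\Lambda(P_f)$ for a linear functional $\Lambda$ independent of $f$, and the assertion follows.
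\end{proof}

\subsection{Proof of the theorem on \texorpdfstring{$C_2$}{C2}-cofiniteness}\label{subsec:proofc2}
\begin{proof}[Proof of Theorem~\ref{thm:main}~(1)]
By Proposition~\ref{prop:unitary}, $W$ is a unitary vertex operator algebra, and the $U^i$ are unitary subalgebras of $W$.
It therefore suffices to prove that $V$ is $C_2$-cofinite when $\omega\in W$; we then apply this to $W$ itself.

By Proposition~\ref{prop:unitary}~(2), $W$ is generated by cofinite Hermitian vectors.
So $\omega$ is a finite linear combination of vectors $v$ as in Proposition~\ref{prop:zeromode}.
For $f\in\Sigma$,
\[
 \wt f=(f|L(0)f)=(f|o(\omega)f),
\]
and the right-hand side is bounded on $\Sigma$.
Hence $K$ is finite-dimensional, and $V$ is $C_2$-cofinite.
\end{proof}

\section{Branching functions and rationality}\label{sec:rat}
In this section $V$ satisfies the hypotheses of Theorem~\ref{thm:rational}, and unitarity is not assumed.
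Let $h$ be the smallest lowest weight of an irreducible $V$-module; it exists by Proposition~\ref{prop:c2facts}.
Section~\ref{subsec:growth} bounds the weights of $L'(0)$ for one subalgebra.
Section~\ref{subsec:projective} deduces that the adjoint module is projective.
Section~\ref{subsec:proofrat} completes the proofs of both theorems.

\subsection{Growth of characters and branching functions}\label{subsec:growth}
For a function $g$ on the upper half-plane and a real number $x$, write $g\preccurlyeq x$ if there are constants $C$ and $m$ with
\[
 |g(\ii t)|\le Ct^{-m}e^{\pi x/(12t)},\qquad 0<t\le1.
\]

\begin{lemma}\label{lem:chargrowth}
For every $M\in\Mod(V)$, we have $\ch_M\preccurlyeq c-24h$.
\end{lemma}
\begin{proof}
Since $M$ has finite length, we may assume that it is irreducible.
By Proposition~\ref{prop:modular}~(1) and \eqref{eq:pseudobound}, for $0<t\le1$,
\[
 \ch_M(\ii t)=\Phi_\varphi(\one,\ii/t)\le Ct^{-m}\ch_G(\ii/t).
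\]
All weights of $G$ are at least $h$, so $\ch_G(\ii/t)\le C'e^{-2\pi(h-c/24)/t}$.
\end{proof}

Fix a positive strongly rational semi-conformal subalgebra $U$ of central charge $c_U$, and put $c'=c-c_U$.
We use the notation of Proposition~\ref{prop:modular}~(2).
Since $U$ is regular, every $M\in\Mod(V)$ decomposes as
\begin{equation}\label{eq:branch}
 M=\bigoplus_{j=0}^rM^j\otimes M_j,\qquad M_j=\Hom_U(M^j,M).
\end{equation}
The operator $L^U(0)$ acts semisimply on the first factors, and $L'(0)$ acts on the second.
The generalized eigenspaces $M_{j,\lambda}$ of $L'(0)$ on $M_j$ are finite-dimensional, and the eigenvalues are rational and bounded below.
Define the \emph{branching functions}
\[
 b_{M,j}(\tau)=\sum_\lambda\dim M_{j,\lambda}\,q^{\lambda-c'/24}.
\]
Then $\ch_M=\sum_j\ch_{M^j}b_{M,j}$.
All coefficients are nonnegative, so the branching functions converge on the upper half-plane.

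\begin{lemma}\label{lem:branchgrowth}
For every $M\in\Mod(V)$ and every $j$, we have $b_{M,j}\preccurlyeq c'-24h$.
\end{lemma}
\begin{proof}
We have $\ch_{M^j}(\ii t)=\sum_lS_{jl}\ch_{M^l}(\ii/t)$.
Since $U$ is positive and $S_{j0}\ne0$, the term $l=0$ dominates as $t\to0$.
Hence there is $\delta>0$ with $\ch_{M^j}(\ii t)\ge\delta e^{\pi c_U/(12t)}$ for $0<t\le1$.
Now use $\ch_{M^j}(\ii t)\,b_{M,j}(\ii t)\le\ch_M(\ii t)$ and Lemma~\ref{lem:chargrowth}.
\end{proof}

\begin{proposition}\label{prop:cosetweights}
Every eigenvalue of $L'(0)$ on an irreducible $V$-module $X$ is at least $h$.
\end{proposition}
\begin{proof}
Choose $\varphi$ for $X$ as in Proposition~\ref{prop:modular}~(1), and apply \eqref{eq:branch} to $G$.
The algebra $E$ acts on the spaces $G_{l,\lambda}$.
Each of them is isomorphic to a direct summand of a generalized weight space of $G$, and so is a projective $E$-module.
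For $u\in U$, the operator $o(u)$ acts only on the first factors in \eqref{eq:branch}. Hence
\begin{equation}\label{eq:factor}
 F_X(u,\tau)=\sum_jF_j(u,\tau)\,b_{X,j}(\tau),\qquad
 \Phi_\varphi(u,\tau)=\sum_lF_l(u,\tau)\,\beta_l(\tau),
\end{equation}
where
\[
 \beta_l(\tau)=\sum_\lambda\varphi_{G_{l,\lambda}}\bigl(e^{2\pi\ii\tau\nu}\bigr)q^{\lambda-c'/24}.
\]
By \eqref{eq:pseudobound} and Lemma~\ref{lem:branchgrowth}, $\beta_l$ is holomorphic and $\beta_l\preccurlyeq c'-24h$.

The square-bracket gradings of $U$ and $V$ agree on $U$, since $L(n)=L^U(n)$ there for $n\ge0$.
Substituting \eqref{eq:factor} into the two formulas of Proposition~\ref{prop:modular} gives
\begin{equation}\label{eq:linear}
 \sum_lF_l(u,\tau)\Bigl(\sum_jS_{jl}\,b_{X,j}(-1/\tau)-\beta_l(\tau)\Bigr)=0,\qquad u\in U.
\end{equation}
The top levels of the $M^l$ are inequivalent simple modules for the Zhu algebra of $U$.
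So we can choose $u^0,\ldots,u^r\in U$ such that $o(u^m)$ acts on the top level of $M^l$ as $\delta_{lm}$.
The leading terms in $q$ then show that the matrix $(F_l(u^m,\tau))$ is invertible when $\operatorname{Im}\tau$ is large.
Each bracket in \eqref{eq:linear} therefore vanishes there, and hence everywhere.

Since $(S_{jl})$ is invertible, $b_{X,j}(-1/\tau)$ is a linear combination of the $\beta_l(\tau)$.
If $X_{j,\lambda}\ne0$, we obtain, for $0<t\le1$,
\[
 e^{\pi(c'-24\lambda)/(12t)}\le b_{X,j}(\ii/t)\le Ct^{-m}e^{\pi(c'-24h)/(12t)}.
\]
Letting $t\to0$ gives $\lambda\ge h$.
\end{proof}

\subsection{Lowest weights and projectivity of the adjoint module}\label{subsec:projective}
Let $(U^i)_{i\in I}$ be the family of subalgebras in Theorem~\ref{thm:rational}.

\begin{lemma}\label{lem:commonvacuum}
Let $w\in M\in\Mod(V)$, and suppose that $L^{U^i}(0)w=0$ for all $i$.
Then there is a homomorphism $V\to M$ sending $\one$ to $w$.
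\end{lemma}
\begin{proof}
Apply \eqref{eq:branch} to $U=U^i$.
By positivity, the kernel of $L^U(0)$ is $\one\otimes M_0$, so $U^i\subseteq A(w)$.
By Lemma~\ref{lem:vacuumlike}, $A(w)$ contains the vertex subalgebra generated by the $U^i$, and hence contains $\omega$.
The second part of that lemma gives the homomorphism.
\end{proof}

\begin{proposition}\label{prop:projective}
Every irreducible $V$-module not isomorphic to $V$ has positive lowest weight, and $V$ is projective in $\Mod(V)$.
\end{proposition}
\begin{proof}
Let $X$ be irreducible with lowest weight $h$, and fix $U=U^i$.
On the top level of $X$ we have $L^U(0)+L'(0)=h$.
The eigenvalues of $L^U(0)$ are nonnegative, and those of $L'(0)$ are at least $h$ by Proposition~\ref{prop:cosetweights}.
So $L^U(0)$ vanishes on the top level.
This holds for every $i$, so Lemma~\ref{lem:commonvacuum} gives a nonzero homomorphism $V\to X$.
Thus $X\cong V$ and $h=0$, which proves the first assertion.

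Now let $M\in\Mod(V)$.
By the first assertion, only composition factors isomorphic to $V$ contribute to $M_{[0]}$, and each contributes its vacuum line.
Hence $L^{U^i}(0)$ is nilpotent on $M_{[0]}$.
It is also semisimple, so it is zero.
By Lemma~\ref{lem:commonvacuum}, evaluation at $\one$ is an isomorphism $\Hom_V(V,M)\cong M_{[0]}$.
The functor $M\mapsto M_{[0]}$ is exact, so $V$ is projective.
\end{proof}

\subsection{Proof of the theorems on rationality}\label{subsec:proofrat}
\begin{proof}[Proof of Theorem~\ref{thm:rational}]
Let $X$ be irreducible.
Since $V\cong V'$ is simple, Proposition~\ref{prop:tensor} gives a surjection $X'\boxtimes X\to V$.
It splits by Proposition~\ref{prop:projective}, so $V$ is a direct summand of $X'\boxtimes X$.

Write $\ell(M)$ for the length of $M$, and let $C$ be the maximum of $\ell(X\boxtimes Y)$ over irreducible $Y$.
Right exactness gives $\ell(X\boxtimes M)\le C\ell(M)$ for all $M$. Hence
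\[
 \dim\End_V(X^{\boxtimes n})\le\ell(X^{\boxtimes n})^2\le C^{2n}<n!
\]
for large $n$.
By Proposition~\ref{prop:EP}, $X$ has a dual $X^*$, and there is a natural isomorphism
\[
 \Hom_V(X,M)\cong\Hom_V(V,M\boxtimes X^*).
\]
The right-hand side preserves surjections in $M$, because $\boxtimes$ is right exact and $V$ is projective.
So every irreducible module is projective, and $\Mod(V)$ is semisimple.

By Proposition~\ref{prop:c2facts}~(2), every weak module is a sum of objects of $\Mod(V)$.
It is therefore a direct sum of irreducible ordinary modules.
Thus $V$ is regular, and in particular rational.
It is positive by Proposition~\ref{prop:projective}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}~(2)]
As in part (1), it suffices to treat $V$ when $\omega\in W$.
By part (1), $V$ is $C_2$-cofinite.
It is simple and self-contragredient, and the $U^i$ are semi-conformal by Proposition~\ref{prop:unitary}.
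So Theorem~\ref{thm:rational} applies.
\end{proof}

\section{Generators of conformal weights one and two}\label{sec:low}
Section~\ref{subsec:cors} proves the two corollaries.
Section~\ref{subsec:bound} gives an explicit bound for strong generators in the Ising case, and closes with a discussion of the hypotheses.

\subsection{Proofs of the corollaries}\label{subsec:cors}
\begin{proof}[Proof of Corollary~\ref{cor:low}]
Each $e\in\mathcal E$ generates a unitary subalgebra, which is a simple unitary Virasoro vertex operator algebra of central charge less than $1$.
By \cite{FQS}, it belongs to the discrete series.
It is therefore strongly rational and positive \cite{Wa,DLM1}.

The space $\mathfrak s$ is spanned by Hermitian vectors, so it generates a unitary subalgebra.
Since $\mathfrak s$ is semisimple, this subalgebra is a tensor product of simple affine vertex operator algebras at positive integral levels \cite[Theorem~4.10]{AL}.
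It is strongly rational and positive as well \cite{DLM1}.
Now apply Theorem~\ref{thm:main}~(2).
The central charge is rational by Proposition~\ref{prop:c2facts}~(3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:largest}]
Apply Theorem~\ref{thm:main}~(1) to the family of all $C_2$-cofinite unitary subalgebras, and Theorem~\ref{thm:main}~(2) to the family of all positive strongly rational ones.
A subalgebra of the second kind inside the commutant of $V^{\mathrm{rat}}$ also lies in $V^{\mathrm{rat}}$.
It is then annihilated by $L(0)$, and so equals $\C\one$.
\end{proof}

\subsection{Strong generators and the hypotheses}\label{subsec:bound}
By \cite{SY}, a rational vertex operator algebra generated by Ising vectors is not strongly generated by $V_2$ unless it is a tensor product of minimal models.
The next proposition bounds the weights that are needed, in a case where the argument of Section~\ref{sec:c2} becomes explicit.

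\begin{proposition}\label{prop:bound}
Let $V$ be unitary of central charge $c$.
Suppose that $\omega=\sum_ix_ie^i$, where $x_i\ge0$ and the $e^i$ are Hermitian Ising vectors.
Then $V$ is strongly generated by its vectors of weight at most $\max(2,3c)$.
\end{proposition}
\begin{proof}
Since $(\omega|\omega)=c/2$ and $(\omega|e^i)=1/4$, we have $\sum_ix_i=2c$.
Let $f\in V_n$ be a unit vector orthogonal to $e^i(-m)V$ for all $i$ and all $m\ge2$.
It suffices to show that $n\le3c$.

Fix $i$, and decompose $V$ under the subalgebra generated by $e^i$ as in Lemma~\ref{lem:decomposition}.
Each summand $M$ has lowest weight $0$, $\frac12$, or $\frac1{16}$, and the corresponding Verma module has a singular vector at level $1$, $2$, or $2$, respectively.
Hence $M/\sum_{m\ge2}e^i(-m)M$ has weights at most $\frac32$.
It follows that $(f|e^i(0)f)\le\frac32$.
Therefore $n=\sum_ix_i(f|e^i(0)f)\le3c$.
\end{proof}

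\begin{remark}\label{rem:hypotheses}
\begin{enumerate}
\item In Theorem~\ref{thm:main}~(1), the $U^i$ cannot be arbitrary $C_2$-cofinite vertex subalgebras.
Let $V$ be the tensor product of the lattice vertex operator algebra $V_{A_1}$, with root $\alpha$, and the Heisenberg algebra of rank two, with an isotropic basis $J^+,J^-$.
Then $V$ is unitary and not $C_2$-cofinite.
Each vector $x=e^\alpha\otimes J^\pm$ satisfies $x_nx=0$ for $n\ge-1$, so it generates a $C_2$-cofinite vertex subalgebra.
These two subalgebras and $V_{A_1}$ generate $V$.

\item Some condition on the ambient algebra is also needed.
The vertex algebra of the degenerate root lattice of type $A_1^{(1)}$ is nonnegatively graded and is generated by two copies of $V_{A_1}$.
If $\delta$ is the null root, the vectors $e^{n\delta}$, $n\in\Z$, are linearly independent modulo $C_2$.

\item Unitarity is used only in Section~\ref{sec:c2}.
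If $C_2$-cofiniteness is known for another reason, Theorem~\ref{thm:rational} applies by itself.
It shows, in particular, that no irrational simple self-contragredient $C_2$-cofinite vertex operator algebra of CFT type is generated by positive strongly rational semi-conformal subalgebras.
Whether Theorem~\ref{thm:main}~(1) holds for semi-conformal subalgebras of an arbitrary vertex operator algebra of CFT type remains open.
\end{enumerate}
\end{remark}

\begin{thebibliography}{CKLW}
\addcontentsline{toc}{section}{References}
\setlength{\itemsep}{1pt}
\bibitem[ABD]{ABD} T. Abe, G. Buhl and C. Dong, Rationality, regularity, and $C_2$-cofiniteness, \emph{Trans. Amer. Math. Soc.} \textbf{356} (2004), 3391--3402.
\bibitem[AL]{AL} C. Ai and X. Lin, On the unitary structures of vertex operator superalgebras, \emph{J. Algebra} \textbf{487} (2017), 217--243.
\bibitem[ALY]{ALY} T. Arakawa, C. H. Lam and H. Yamada, Zhu's algebra, $C_2$-algebra and $C_2$-cofiniteness of parafermion vertex operator algebras, \emph{Adv. Math.} \textbf{264} (2014), 261--295.
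\bibitem[Bu]{Bu} G. Buhl, A spanning set for VOA modules, \emph{J. Algebra} \textbf{254} (2002), 125--151.
\bibitem[CM]{CM} S. Carnahan and M. Miyamoto, Regularity of fixed-point vertex operator subalgebras, arXiv:1603.05645.
\bibitem[CKLW]{CKLW} S. Carpi, Y. Kawahigashi, R. Longo and M. Weiner, From vertex operator algebras to conformal nets and back, \emph{Mem. Amer. Math. Soc.} \textbf{254} (2018), no.~1213.
\bibitem[DGH]{DGH} C. Dong, R. L. Griess, Jr. and G. H\"ohn, Framed vertex operator algebras, codes and the moonshine module, \emph{Comm. Math. Phys.} \textbf{193} (1998), 407--448.
\bibitem[DJX]{DJX} C. Dong, X. Jiao and F. Xu, Quantum dimensions and quantum Galois theory, \emph{Trans. Amer. Math. Soc.} \textbf{365} (2013), 6441--6469.
\bibitem[DJY]{DJY} C. Dong, X. Jiao and N. Yu, 6A-algebra and its representations, \emph{J. Algebra} \textbf{533} (2019), 174--210.
\bibitem[DLM]{DLM1} C. Dong, H. Li and G. Mason, Regularity of rational vertex operator algebras, \emph{Adv. Math.} \textbf{132} (1997), 148--166.
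\bibitem[DL]{DL} C. Dong and X. Lin, Unitary vertex operator algebras, \emph{J. Algebra} \textbf{397} (2014), 252--277.
\bibitem[DM]{DM} C. Dong and G. Mason, Rational vertex operator algebras and the effective central charge, \emph{Int. Math. Res. Not.} \textbf{2004}, no.~56, 2989--3008.
\bibitem[DMZ]{DMZ} C. Dong, G. Mason and Y. Zhu, Discrete series of the Virasoro algebra and the moonshine module, Proc. Sympos. Pure Math. \textbf{56}, Part~2, Amer. Math. Soc., 1994, 295--316.
\bibitem[DR]{DR} C. Dong and L. Ren, Representations of the parafermion vertex operator algebras, \emph{Adv. Math.} \textbf{315} (2017), 88--101.
\bibitem[EP]{EP} P. Etingof and D. Penneys, Rigidity of non-negligible objects of moderate growth in semisimple braided categories, arXiv:2412.17681.
\bibitem[FHL]{FHL} I. Frenkel, Y.-Z. Huang and J. Lepowsky, On axiomatic approaches to vertex operator algebras and modules, \emph{Mem. Amer. Math. Soc.} \textbf{104} (1993), no.~494.
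\bibitem[FQS]{FQS} D. Friedan, Z. Qiu and S. Shenker, Details of the non-unitarity proof for highest weight representations of the Virasoro algebra, \emph{Comm. Math. Phys.} \textbf{107} (1986), 535--542.
\bibitem[FILS]{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon, Phase transitions and reflection positivity. I, \emph{Comm. Math. Phys.} \textbf{62} (1978), 1--34.
\bibitem[GZ]{GZ} B. Gui and H. Zhang, How are pseudo-$q$-traces related to (co)ends?, arXiv:2508.04532.
\bibitem[H1]{H1} Y.-Z. Huang, Rigidity and modularity of vertex tensor categories, \emph{Commun. Contemp. Math.} \textbf{10} (2008), 871--911.
\bibitem[H2]{H2} Y.-Z. Huang, Cofiniteness conditions, projective covers and the logarithmic tensor product theory, \emph{J. Pure Appl. Algebra} \textbf{213} (2009), 458--475.
\bibitem[HLZ]{HLZ} Y.-Z. Huang, J. Lepowsky and L. Zhang, Logarithmic tensor category theory, I--VIII; Part VIII is arXiv:1110.1931.
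\bibitem[JLY]{JLY} C. Jiang, C. H. Lam and H. Yamauchi, The classification of vertex operator algebras of OZ-type generated by Ising vectors of $\sigma$-type, \emph{Adv. Math.} \textbf{465} (2025), Paper No.~110146.
\bibitem[KW]{KW} V. Kac and M. Wakimoto, Modular and conformal invariance constraints in representation theory of affine algebras, \emph{Adv. Math.} \textbf{70} (1988), 156--236.
\bibitem[LYY]{LYY} C. H. Lam, H. Yamada and H. Yamauchi, McKay's observation and vertex operator algebras generated by two conformal vectors of central charge $1/2$, \emph{Int. Math. Res. Pap.} \textbf{2005}, no.~3, 117--181.
\bibitem[LL]{LL} J. Lepowsky and H. Li, \emph{Introduction to Vertex Operator Algebras and Their Representations}, Progr. Math. \textbf{227}, Birkh\"auser, 2004.
\bibitem[Li]{Li} H. Li, Some finiteness properties of regular vertex operator algebras, \emph{J. Algebra} \textbf{212} (1999), 495--514.
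\bibitem[Mc]{Mc} R. McRae, On rationality for $C_2$-cofinite vertex operator algebras, \emph{Camb. J. Math.} \textbf{14} (2026); arXiv:2108.01898.
\bibitem[M1]{M1} M. Miyamoto, Griess algebras and conformal vectors in vertex operator algebras, \emph{J. Algebra} \textbf{179} (1996), 523--548.
\bibitem[M2]{M2} M. Miyamoto, Modular invariance of vertex operator algebras satisfying $C_2$-cofiniteness, \emph{Duke Math. J.} \textbf{122} (2004), 51--91.
\bibitem[OAI]{OAI} OpenAI, Strongly rational unitary vertex operator algebras and conformal nets, preprint, 2026, github.com/openai/math.
\bibitem[RTT]{RTT} C. Raymond, Y. Tanimoto and J. E. Tener, Unitary vertex algebras and Wightman conformal field theories, \emph{Comm. Math. Phys.} \textbf{395} (2022), 299--330.
\bibitem[Ri]{Ri} A. Riesen, Associated varieties of finite-group orbifolds, arXiv:2611.03611.
\bibitem[Sa]{Sa} S. Sakuma, 6-transposition property of $\tau$-involutions of vertex operator algebras, \emph{Int. Math. Res. Not.} \textbf{2007}, Art. ID rnm030.
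\bibitem[SaY]{SaY} S. Sakuma and H. Yamauchi, Vertex operator algebra with two Miyamoto involutions generating $S_3$, \emph{J. Algebra} \textbf{267} (2003), 272--297.
\bibitem[SY]{SY} J. Sun and R. Yang, Classification and $C_2$-cofiniteness of rational vertex operator algebras generated in low conformal weights, arXiv:2611.06983.
\bibitem[WY]{WY} H. Wang and J. Yang, Equivalence between rationality and modular invariance under $C_2$-cofiniteness, arXiv:2610.36565.
\bibitem[Wa]{Wa} W. Wang, Rationality of Virasoro vertex operator algebras, \emph{Int. Math. Res. Not.} \textbf{1993}, no.~7, 197--211.
\bibitem[Z]{Z} Y. Zhu, Modular invariance of characters of vertex operator algebras, \emph{J. Amer. Math. Soc.} \textbf{9} (1996), 237--302.
\end{thebibliography}
\end{document}
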